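\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Hil}{\mathscr H}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}

\title{Asymptotic Freedom of the $O(N)$ Nonlinear $\sigma$-Models\\ Constructed from Their S-Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the short-distance behavior of the two-dimensional $O(N)$ $\sigma$-models, $N\ge3$, defined in Algebraic Quantum Field Theory by the Zamolodchikov S-matrix with mass $m$.

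First, we compute the largest vacuum correlation between operators of norm one and charges $\pm q$ at distance $r\le1/m$. For $L=\log(q/mr)$ large and $q\ge L^4$, its logarithm is $-\pi^2q^2/((N-2)L^2)$ to leading order. This term and the first correction are those of a free massless field whose coupling runs with the two-loop $\beta$-function of the $\sigma$-model.

Second, we prove that a Noether current of these models cannot have a finite Schwinger term, so that its two-point function is unbounded at large momenta. For $N=3$ this consequence of asymptotic freedom has been disputed since the 1990s.

The proofs use neither perturbation theory nor the Bethe ansatz. The existence of local observables is obtained along the way.
\end{abstract}

\section{Introduction}

The two-dimensional $O(N)$ nonlinear $\sigma$-models with $N\ge3$ are studied above all for a property they are believed to share with non-Abelian gauge theories, namely asymptotic freedom. Perturbation theory predicts \cite{Po,BZ} that their coupling obeys
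\begin{equation}\label{beta}
\mu\frac{dg^2}{d\mu}=-\beta_0g^4-\beta_1g^6+\dots,\qquad \beta_0=\frac{N-2}{2\pi},\quad\beta_1=\frac{N-2}{4\pi^2},
\end{equation}
and hence vanishes logarithmically at high energies. The validity of this prediction beyond perturbation theory has long been debated, see \cite{Se}.

The models can also be defined without a Lagrangian, by the factorizing S-matrix of the Zamolodchikovs \cite{ZZ}. Lechner and Sch\"utzenhofer \cite{LS} constructed from it the algebras of wedge regions. Alazzawi \cite{Al} and Alazzawi and Lechner \cite{AL}, extending \cite{BL,Le}, reduced the existence of local observables to a conjecture on analytic intertwiners. The only data of this construction are a mass and the S-matrix. Whether the resulting theory is asymptotically free is therefore a well-posed question, and it decides whether the theory deserves the name of the $\sigma$-model. The controversy about this property is reviewed in \cite[Ch.~4]{Al}.

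The evidence so far has been of two kinds. Following Polyakov and Wiegmann \cite{PW}, Hasenfratz, Maggiore and Niedermayer \cite{HMN} computed the energy at finite charge density from the Bethe ansatz and found agreement with \eqref{beta}. The Bethe ansatz is an assumption there. Balog and Niedermaier \cite{BN} studied the form factor series of the $O(3)$ current. Asymptotic freedom requires its two-point function to be unbounded, although each term of the series is bounded. They obtained the divergence from a scaling hypothesis, which Patrascioiu and Seiler contested \cite{PS}. (For $N\ge4$ a divergence is already indicated by the two-particle form factor \cite{KW}.) On the lattice side, recent preprints \cite{OA} treat the continuum limit for $N=3$ and the mass asymptotics for $N=4$. To our knowledge no lattice limit has been identified with the theory considered here.

In this paper we prove two statements about the vacuum of that theory. Theorem \ref{main} gives, with matching upper and lower bounds, the largest correlation between operators of large opposite charges at short distance. The charge need only be as large as a power of the logarithm of the distance. The result exhibits a coupling which runs with both coefficients in \eqref{beta}. Theorem \ref{current} states that the Schwinger term of the Noether current is infinite. It rests on a model-independent result: a finite Schwinger term forces charged correlations to decay faster than Theorem \ref{main} allows. Our upper bound also implies modular nuclearity at all distances, so no conjecture is needed.

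The correlations turn out to be governed by a Coulomb gas in rapidity space, built from the kernel of \cite{HMN}. Coulomb gas estimates were used by Kozlowski \cite{Ko} to bound explicit form factor series in the Sinh-Gordon model from above. Here the bounds concern all operators of a wedge algebra, and they are attained. Our trial operators use the minimal form factors of \cite{KW} and normal ordered expansions as in \cite{BC}. The analysis of the current follows ideas of L\"uscher and Mack \cite{LM} and of McBryan and Spencer \cite{MS}. Noncommutative $L^p$-norms replace the usual domain assumptions; see \cite{FS} for another use of such norms on a light ray.

Section 2 fixes the framework. Section 3 treats the correlations at large charge and Section 4 the current. Section 5 lists what remains open. Two technical proofs and some background material are placed in the appendices.

\section{Preliminaries}

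\subsection{The S-Matrix}

Fix $N\ge3$ and put $\nu=1/(N-2)$. Let
\[
j(\zeta)=\frac{\Gamma(\frac12+y)\Gamma(\nu+y)}{\Gamma(y)\Gamma(\frac12+\nu+y)},\quad y=\frac{\zeta}{2\pi i},\qquad s(\zeta)=\frac{j(\zeta)}{j(-\zeta)} .
\]
On $\mathbb C^N\otimes\mathbb C^N$ the S-matrix is
\[
S^{\alpha\beta}_{\gamma\delta}=\sigma_1\delta^{\alpha\beta}\delta_{\gamma\delta}+\sigma_2\delta^\alpha_\delta\delta^\beta_\gamma+\sigma_3\delta^\alpha_\gamma\delta^\beta_\delta,
\]
with $\sigma_2(\zeta)=\sigma_2(i\pi-\zeta)=\zeta s(\zeta)/(\zeta-2\pi i\nu)$ and $\sigma_3(\zeta)=\sigma_1(i\pi-\zeta)=-2\pi i\nu\sigma_2(\zeta)/\zeta$.\footnote{These are the amplitudes of \cite[Ch.~4]{Al}. We attach $\sigma_2$ to the flip, as required by the braid form of the Yang-Baxter equation used in the construction.} Its eigenvalues on symmetric traceless, antisymmetric and invariant tensors are
\[
s=\sigma_2+\sigma_3,\qquad -s\,\frac{\zeta+2\pi i\nu}{\zeta-2\pi i\nu},\qquad s\,\frac{(\zeta+2\pi i\nu)(\zeta+i\pi)}{(\zeta-2\pi i\nu)(\zeta-i\pi)} .
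\]
Fix $\kappa\in(0,1)$ such that $S$ is bounded and analytic for $-2\kappa\le\im\zeta\le\pi+2\kappa$. It is unitary on $\R$, and the eigenvalues show that
\begin{equation}\label{dom}
S(0)=-1,\qquad \|S(\zeta)\|=|s(\zeta)|\quad\text{for } -\kappa<\im\zeta\le0 .
\end{equation}
Malmsten's integral for $\log\Gamma$ gives, for $\im\zeta>0$,
\begin{equation}\label{malm}
\log j(\zeta)=-\int_0^\infty K(k)e^{ik\zeta}\frac{dk}k,\qquad K(k)=\frac{1-e^{-2\pi\nu|k|}}{1+e^{-\pi|k|}} .
\end{equation}

\subsection{Wedge Algebras}

The $n$-particle space consists of the $\Psi\in L^2(\R^n)\otimes(\mathbb C^N)^{\otimes n}$ with
\begin{equation}\label{sym}
\Psi(\dots,\theta_k,\theta_{k+1},\dots)=S(\theta_{k+1}-\theta_k)_{k,k+1}\Psi(\dots,\theta_{k+1},\theta_k,\dots).
\end{equation}
The Fock space $\Hil$ has the vacuum $\Omega$, with state $\omega$, and the subspace $\mathcal D$ of finite particle number. The creation and annihilation operators satisfy
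\begin{equation}\label{ZF}
\begin{aligned}
z^\dagger_\alpha(\theta)z^\dagger_\beta(\theta')&=S^{\gamma\delta}_{\alpha\beta}(\theta-\theta')z^\dagger_\gamma(\theta')z^\dagger_\delta(\theta),\\
z_\alpha(\theta)z^\dagger_\beta(\theta')&=S^{\alpha\gamma}_{\beta\delta}(\theta'-\theta)z^\dagger_\gamma(\theta')z_\delta(\theta)+\delta_{\alpha\beta}\delta(\theta-\theta').
\end{aligned}
\end{equation}
The field is $\phi(f)=\int(f^{+,\alpha}z^\dagger_\alpha+f^{-,\alpha}z_\alpha)\,d\theta$, where $f^\pm$ are the restrictions of the Fourier transform to the two mass shells.

Write $x=x_+n_++x_-n_-$ with $n_\pm=(\pm1,1)$. The right wedge is $W_R=\{x_\pm>0\}$, and $W_L=-W_R$. The translations are $U(x)=e^{i(x_+P_+-x_-P_-)}$, where $P_\pm$ multiplies by $m\sum_je^{\mp\theta_j}$. The Hamiltonian is $H=(P_++P_-)/2$. A real number $r$, used as a translation, means $(0,r)$.

The von Neumann algebra $\F(W_L+x)$ is generated by the self-adjoint closures of the $\phi(f)$ with real $f$ supported in $W_L+x$. Its commutant is $\F(W_R+x)$. Double cone algebras are intersections of wedge algebras. We use the following known facts, none of which depends on the intertwiner conjecture.

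\begin{proposition}[{\cite{LS}, \cite[Sects.~3.4, 3.5]{Al}, \cite{AL}}]\label{known}
The wedge algebras are isotonous and covariant under the Poincar\'e group and $O(N)$. Moreover:
\begin{itemize}
\item[i)] $\Omega$ is cyclic and separating for $\F(W_R)$. The modular group $\Delta^{it}$ consists of boosts, and the modular conjugation $J$ is the PCT operator. For $A\in\F(W_R)$ and $x_\pm\ge0$,
\[
\Delta^{1/4}U(x)A\Omega=e^{-x_+P_+-x_-P_-}\Delta^{1/4}A\Omega .
\]
We put $\Xi(s)A=e^{-sH}\Delta^{1/4}A\Omega$ and denote its $n$-particle part by $\Xi_n(s)A$.
\item[ii)] $\Psi=(A\Omega)_n$ continues analytically to the points $\theta-i\lambda$ with $\pi>\lambda_1>\dots>\lambda_n>0$. There
\[
\|\Psi(\theta-i\lambda)\|\le(C/d(\lambda))^{n/2}\|A\|,\qquad d(\lambda)=\min_k\{\pi-\lambda_1,\lambda_k-\lambda_{k+1},\lambda_n\}.
\]
It also continues to $\lambda\in(0,\pi)^n$ with all $|\lambda_k-\lambda_l|<\kappa$. At $\lambda=(\frac\pi2,\dots,\frac\pi2)$ it equals $(\Delta^{1/4}A\Omega)_n$.
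\item[iii)] Consider the tube over the cube of side $\kappa/n$ centered at this point. For $s>0$, the function $(U(s/2)A\Omega)_n$ has Hardy $H^2$-norm at most $C_s^n\|A\|$ on it. Evaluation at the center, followed by $e^{-sH/2}$, is a nuclear map from this Hardy space to $L^2$, with nuclear norm at most $(C_sn)^n$. The same holds with $\kappa/2$ in place of $\kappa$.
\item[iv)] If all $\Xi(s)$, $s>0$, are nuclear, then the split property for wedges holds, $\Omega$ is cyclic for all double cone algebras, and the theory is asymptotically complete with S-matrix $S$.
\end{itemize}
\end{proposition}

\subsection{Charged Correlations and the Running Coupling}\label{sec:def}

Let $Q$ generate the rotations in the 1-2 plane, normalized so that $\mathbf e=(1,i,0,\dots,0)/\sqrt2$ has charge one. An operator $B$ has \emph{charge} $q$ if $e^{i\alpha Q}Be^{-i\alpha Q}=e^{iq\alpha}B$.

\begin{definition}
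For $r>0$ and $q\in\mathbb N$, let $Z(r,q)$ be the supremum of $|\omega(AB)|$ over all $A\in\F(W_L)$ of charge $-q$ and $B\in\F(W_R+r)$ of charge $q$, with $\|A\|,\|B\|\le1$.
\end{definition}

For $A=JA_0J$ and $B=U(r)B_0U(r)^*$ we have $\omega(AB)=\la\Xi(r/2)A_0,\Xi(r/2)B_0\ra$. Hence
\begin{equation}\label{ZXi}
Z(r,q)=\sup\{\|\Xi(r/2)B\|^2:\ B\in\F(W_R)\text{ of charge }q,\ \|B\|\le1\}.
\end{equation}
We define
\begin{equation}\label{defI}
I=\frac{\pi q^2}{4|\log Z(r,q)|},\qquad t=\log\frac{q}{2Imr}.
\end{equation}

The following heuristic picture motivates \eqref{defI}. It is not used in any proof. At large charge the spin stays near the great circle in the 1-2 plane, and its phase is a free massless field with stiffness $1/g^2$. The charge $q$ flows from one half-line to the other through the two Euclidean half-planes. Each of them has conductance $I/\pi$, where $I=\int d\varrho/(\varrho g^2)$ and $\varrho$ is the distance from the gap. The flow thus has weight $\exp(-\pi q^2/4I)$. The local momentum scale is the phase gradient $q/(2I\varrho)$, which decreases from $me^t$ at $\varrho=r$ to $m$. So $I$ is the integral of $1/g^2$ over $t$ logarithmic units of scale. An ultraviolet fixed point with $g\ne0$ would give $I=O(t)$, whereas \eqref{beta} predicts
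\begin{equation}\label{pred}
I=\frac{\beta_0}2t^2+\frac{\beta_1}{\beta_0}\,t\log t+O(t).
\end{equation}

\section{Vacuum Correlations at Large Charge}

In this section the constants $C,c>0$ depend only on $N$, unless indicated by a subscript. We write $u(\theta)=mr\cosh\theta$ and $L=\log(q/mr)$. The pair $(r,q)$ is called \emph{admissible} if
\[
mr\le1,\qquad L\ge L_0,\qquad q\ge L^4,
\]
where $L_0$ is a sufficiently large constant. If $(r,q)$ is admissible, so is $(r,n)$ for every $n\ge q$.

\subsection{A Coulomb Gas}

Let $\widehat f(k)=\int f(\theta)e^{ik\theta}d\theta$. For $b\in\{\pi/2,\pi\}$ define
\[
w_b(\zeta)=j(\zeta)\exp\int_0^\infty K(k)(1-\tanh bk)\cos k\zeta\,\frac{dk}k,\qquad \widehat V_b(k)=\pi K(k)\frac{\tanh b|k|}{|k|}.
\]
The function $w_b$ is meromorphic for $|\im\zeta|<2b$ and tends to $1$ as $\re\zeta\to\pm\infty$, locally uniformly in $\im\zeta$. For $-\kappa<\im\zeta<2b$ it is analytic, and its only zero is a simple one at $0$. By \eqref{malm},
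\begin{equation}\label{w}
s(\zeta)=\frac{w_b(\zeta)}{w_b(-\zeta)},\qquad |w_b(\theta)|=e^{-V_b(\theta)},\qquad |w_b(\theta+ib)|=1\qquad(\theta\in\R).
\end{equation}
Put $V=V_{\pi/2}$ and $\la\rho,V\rho\ra=\iint\rho(\theta)V(\theta-\theta')\rho(\theta')\,d\theta\,d\theta'\ge0$. The energy of the gas is
\[
\mathcal E(\rho)=\la\rho,V\rho\ra+\int u\rho,\qquad E(r,q)=\inf\Big\{\mathcal E(\rho):\ \rho\ge0\text{ bounded},\ \int\rho=q\Big\}.
\]
Clearly $E(r,q)\le Cq^2$ for $mr\le1$. Rescaling $\rho$ gives $E(r,q)\le\frac qnE(r,n)$ for $n\ge q$.

\begin{proposition}\label{energy}
For $L\ge L_0$,
\[
E(r,q)=\frac{\pi^2\nu q^2}{L^2}\Big(1+(4-2\nu)\frac{\log L}L+O\Big(\frac1L\Big)\Big).
\]
\end{proposition}

The proof is given in Appendix \ref{app:energy}. To handle point charges, define $V_b^\varepsilon$ by its Fourier transform $\widehat V_b(k)e^{-\varepsilon|k|}$.

\begin{lemma}\label{reg}
Let $p\le n$, $\varepsilon=n^{-3}$ and $\mu=\sum_{j\le p}\delta_{\theta_j}$. Then
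\[
\sum_{i\ne j}V_b(\theta_i-\theta_j)\ge\la\mu,V_b^\varepsilon\mu\ra-Cn\log2n .
\]
\end{lemma}

\begin{proof}
The function $V_0=\frac12\log(1+\theta^{-2})$ has Fourier transform $\pi(1-e^{-|k|})/|k|$, and
\[
V_0^\varepsilon(\theta)=\tfrac12\log\frac{\theta^2+(1+\varepsilon)^2}{\theta^2+\varepsilon^2}\le V_0(\theta)+\varepsilon .
\]
The difference $\widehat V_b-\widehat V_0$ is bounded and decays exponentially. Hence $V_b\ge V_b^\varepsilon-C\varepsilon$ and $V^\varepsilon_b(0)\le C+\log(1/\varepsilon)$. Sum over the pairs.
\end{proof}

\subsection{The Upper Bound}

Let $A\in\F(W_R)$ with $\|A\|\le1$. Put $\Psi=(A\Omega)_n$ and $\delta=n^{-2}$.

\begin{lemma}\label{walls}
$\Psi$ is analytic on the tube over $\mathcal B=\{\lambda\in(0,\pi)^n:\lambda_l-\lambda_k<\kappa\text{ for }k<l\}$. Equation \eqref{sym} holds there whenever both sides are defined. Furthermore,
\[
\|\Psi(\theta-i\lambda)\|\le(2n)^{Cn}\qquad\text{for }\pi-\delta\ge\lambda_1\ge\dots\ge\lambda_n\ge\delta .
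\]
\end{lemma}

\begin{proof}
Let $\lambda\in\mathcal B$ have distinct entries, and sort them by adjacent transpositions. This produces one factor $S(\zeta_l-\zeta_k)$ in \eqref{sym} for each pair $k<l$ with $\lambda_k<\lambda_l$. Its argument has imaginary part in $(-\kappa,0)$. So Proposition \ref{known} ii) continues $\Psi$ to each of the convex chambers into which the hyperplanes $\lambda_k=\lambda_l$ cut $\mathcal B$. Each chamber meets the region $|\lambda_k-\lambda_l|<\kappa$, where the continuations agree with the known one. Bochner's tube theorem extends $\Psi$ to the convex hull $\mathcal B$. Equation \eqref{sym} persists by analyticity.

For the bound, let $\zeta=\theta-i\lambda$ be as stated, $v=(1,2,\dots,n)$ and $|z|\le\eta=\kappa\delta/2n$. At $\zeta+zv$ each sorting factor has norm at most $1+C\delta$, so their product has norm at most $C$. There is a set $Y\subset\R$ of at most $n^2$ points such that the sorted imaginary parts of $\zeta+zv$ satisfy $d\ge\min(\delta/2,\operatorname{dist}(\im z,Y))$. The portion of the disc on which $\operatorname{dist}(\im z,Y)<a$ is at most $2n^2a/\eta$. So the mean of $\log(1/d)$ over the disc is at most $C\log2n$. Since $\log\|\Psi(\zeta+zv)\|$ is subharmonic in $z$, the claim follows.
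\end{proof}

\begin{proposition}\label{pointwise}
$\|(\Delta^{1/4}A\Omega)_n(\theta)\|\le(2n)^{Cn}\exp\big(-\sum_{i<j}V(\theta_i-\theta_j)\big)$.
\end{proposition}

\begin{proof}
We move the variables away from the middle line one at a time. Consider points $\zeta$ which have $p$ consecutive entries $\theta_j-i\pi/2$ with distinct real $\theta_j$, preceded by entries with $\lambda=\pi-\delta$ and followed by entries with $\lambda=\delta$. Let $M_p$ be the supremum of $\|\Psi(\zeta)\|\exp\sum_{i<j\le p}V(\theta_i-\theta_j)$ over such points. Lemma \ref{walls} bounds $M_0$. It therefore suffices to show $M_{p+1}\le e^{Cn\delta}M_p$.

Fix the outer entries and $p$ middle entries $\theta_1,\dots,\theta_p$. Let $z-i\pi/2$ be one more variable. Let $G_-(z)$ be the value of $\Psi$ with this variable placed immediately before the middle entries, and $G_+(z)$ the value with it placed immediately after them. With $b=\pi/2-\delta$, the function $G_\pm$ is bounded on $0\le\pm\im z\le b$ and analytic in a neighborhood of that strip. Near $\R$,
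\[
G_-(z)=S(\theta_1-z)\cdots S(\theta_p-z)\,G_+(z),
\]
with the factors acting on successive pairs of indices. Both functions vanish at $z=\theta_j$: move $z$ next to $\theta_j$ by \eqref{sym} and use $S(0)=-1$. Hence, with $w=w_{\pi/2}$, the functions
\[
H_\pm(z)=G_\pm(z)\prod_{j=1}^pw(\pm(z-\theta_j))^{-1}
\]
are also bounded and analytic on these strips, and analytic across $\R$. By \eqref{dom} and \eqref{w}, $\|H_-\|=\|H_+\|$ on $\R$, and $\|H_-\|\le\|H_+\|$ slightly above $\R$.

Put $g=\log\|H_\pm\|$ for $\pm\im z\ge0$. Near $\R$ this function dominates the subharmonic function $\log\|H_-\|$, with equality on $\R$. So $g$ is subharmonic on $|\im z|<b$, and it is bounded above. By the Phragm\'en-Lindel\"of principle it is bounded by its supremum on the lines $\im z=\pm b$. On those lines each factor $|w|$ is at least $e^{-C\delta}$, by \eqref{w}. For real $z$, on the other hand,
\[
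g(z)=\log\|G_-(z)\|+\sum_jV(z-\theta_j).
\]
This proves $M_{p+1}\le e^{Cn\delta}M_p$.
\end{proof}

Let $\Gamma_n(r)$ be the integral over $\R^n$ of $e^{-\sum_ju(\theta_j)}$ times the square of the majorant in Proposition \ref{pointwise}. Then $\|\Xi_n(r/2)\|^2\le\Gamma_n(r)<\infty$.

\begin{corollary}\label{upper}
For admissible $(r,q)$,
\[
\Gamma_q(r)\le e^{-E(r,q)+Cq\log q},\qquad Z(r,q)\le e^{-E(r,q)+Cq\log q}.
\]
\end{corollary}

\begin{proof}
Let $\mu=\sum_{j\le q}\delta_{\theta_j}$ and $\varepsilon=q^{-3}$. Let $\rho$ be the convolution of $\mu$ with the uniform probability density on $[-1/q,1/q]$. Since $\widehat V(k)(1-e^{-\varepsilon|k|})\le C\varepsilon$ and $\|\rho\|_2^2\le q^3$, we have $\la\rho,V\rho\ra\le\la\mu,V^\varepsilon\mu\ra+C$. Also $\int u\rho\le(1+1/q)\sum u(\theta_j)$. Lemma \ref{reg} and $E(r,q)\le Cq^2$ now give
\[
\sum_{i\ne j}V(\theta_i-\theta_j)+\Big(1-\frac1q\Big)\sum_ju(\theta_j)\ge E(r,q)-Cq\log q .
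\]
As $\int e^{-u/q}d\theta\le CL$, the first bound follows.

A vector of charge $q$ has no components with fewer than $q$ particles. So $Z(r,q)\le\sum_{n\ge q}\Gamma_n(r)$ by \eqref{ZXi}. For $q\le n\le2q$ use $E(r,n)\ge E(r,q)$. For $n>2q$ use
\[
E(r,n)\ge E(r,q)+\tfrac12E(r,n)\ge E(r,q)+cn^{3/2},
\]
which follows from Proposition \ref{energy} and admissibility of $(r,n)$.
\end{proof}

\subsection{The Lower Bound}

Let $h$ be analytic near the strip $0\le\im\zeta\le\pi$, with Gaussian decay in the strip. Put
\[
\psi(\zeta)=\prod_{i<j}w_\pi(\zeta_j-\zeta_i)\prod_{j=1}^qh(\zeta_j),\qquad
\psi_p(\theta)=\psi(\theta_1,\dots,\theta_p,\theta_{p+1}+i\pi,\dots,\theta_q+i\pi),
\]
and $\Lambda=\sum_{p=0}^q\|\psi_p\|_2$.

\begin{lemma}\label{trial}
For $q\ge2$ and $h\neq0$,
\[
Z(r,q)^{1/2}\ge q^{-Cq}\Lambda^{-1}\Big(\int|\psi(\theta_1+\tfrac{i\pi}2,\dots,\theta_q+\tfrac{i\pi}2)|^2e^{-\sum u(\theta_j)}d^q\theta\Big)^{1/2}-2^{1-q^3}.
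\]
\end{lemma}

\begin{proof}
\emph{Step 1: a scalar subalgebra.} For real $\theta$ put $X(\theta)=\mathbf e^\alpha z^\dagger_\alpha(\theta)$ and $X(\theta+i\pi)=\mathbf e^\alpha z_\alpha(\theta)$. We have $\sum_\alpha\mathbf e^\alpha\mathbf e^\alpha=0$ and $(\sigma_1+\sigma_2)(\theta)=s(i\pi-\theta)$. So \eqref{ZF} and the adjoint of its first line give
\begin{equation}\label{XX}
X(\zeta)X(\zeta')=s(\zeta-\zeta')X(\zeta')X(\zeta),\qquad\im(\zeta-\zeta')\in\{0,\pi\}.
\end{equation}
Let $k$ be in the Hardy space $H^2$ of the polystrip $0<\im\zeta_j<\pi$. Define
\[
T(k)=\int_{(\R\cup(\R+i\pi))^q}k(\zeta)X(\zeta_1)\cdots X(\zeta_q)\,d^q\zeta,
\]
where both lines run from left to right and each term is normal ordered by \eqref{XX}. The result is
\begin{equation}\label{normal}
T(k)=\sum_{p=0}^q\frac1{p!(q-p)!}\int_{\R^p\times(\R+i\pi)^{q-p}}\tilde k(\zeta)X(\zeta_1)\cdots X(\zeta_q)\,d^q\zeta .
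\end{equation}
Here $\tilde k(\zeta)=\sum_\sigma k(\zeta^\sigma)\prod s(\zeta_l-\zeta_j)$. The sum runs over permutations, and the product over the pairs $j<l$ for which $\zeta_l$ precedes $\zeta_j$ in $\zeta^\sigma$.

On vectors with at most $n$ particles, a term of \eqref{normal} has norm at most $(n+q)^{q/2}$ times the $L^2$-norm of its kernel. The same holds for the formal adjoint $T(k)^\dagger$. So both operators are defined on $\mathcal D$, preserve it, and depend continuously on $k$.

For $g\in C_c^\infty(W_L)$ we have $g^+(\theta+i\pi)=g^-(\theta)$, and therefore
\[
T(g_1^+\otimes\dots\otimes g_q^+)=\phi(g_1\mathbf e)\cdots\phi(g_q\mathbf e).
\]
These $g^+$ form a dense boost invariant subspace of the one-particle domain of $\Delta^{-1/2}$. They are thus a core, that is, they are dense in the Hardy space of the strip. By continuity,
\begin{equation}\label{weak}
\la\Phi,YT(k)\Phi'\ra=\la T(k)^\dagger\Phi,Y\Phi'\ra\qquad(Y\in\F(W_R),\ \Phi,\Phi'\in\mathcal D)
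\end{equation}
for all $k\in H^2$.

\emph{Step 2: there is $k\in H^2$ with $\tilde k=\psi$.} The poles of $w_\pi$ in $|\im\zeta|\le\pi$ are removed by the factor $(\zeta+i\pi)(\zeta+2\pi i\nu)$. Put
\[
\Pi_0(\zeta)=\prod_{j<l}(\zeta_l-\zeta_j+i\pi)(\zeta_l-\zeta_j+2\pi i\nu).
\]
The polynomials $\Pi_0(\zeta^\sigma)$ have no common zero, as one sees by ordering the variables by increasing imaginary part. The Nullstellensatz, followed by averaging over permutations, gives a polynomial multiple $\Pi$ of $\Pi_0$ with $\sum_\sigma\Pi(\zeta^\sigma)=1$. Then $k=\Pi\psi$ lies in $H^2$. By \eqref{w} we have $\psi(\zeta^\sigma)\prod s(\zeta_l-\zeta_j)=\psi(\zeta)$, so $\tilde k=\psi$. For $T=T(k)$ we obtain
\[
T\Omega=(q!)^{-1/2}\psi\,\mathbf e^{\otimes q},\qquad \|T\Phi\|,\ \|T^\dagger\Phi\|\le\Lambda(n+q)^{q/2}\|\Phi\|
\]
for $\Phi$ with at most $n$ particles.

\emph{Step 3: truncation.} By \eqref{weak}, $Y\Phi\mapsto YT\Phi$ defines a closable operator on the span of $\F(W_R)\mathcal D$. Its closure $\widehat T$ is affiliated with $\F(W_L)$, has charge $q$, and satisfies $\widehat T^*\supset T^\dagger$. Let $\ell=q^3$ and $M=2\Lambda(2\ell q)^{q/2}$, and put
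\[
A=M^{-1}\widehat T\,1_{[0,M]}(|\widehat T|)\in\F(W_L).
\]
Then $\|A\|\le1$ and $A$ has charge $q$. The vector $\Phi=M^{-1}T\Omega-A\Omega$ satisfies
\[
\|\Phi\|\le M^{-2\ell}\|(T^\dagger T)^\ell\Omega\|\le4^{-\ell},\qquad
\|\Delta^{-1/2}\Phi\|\le M^{-1}\|T^\dagger\Omega\|+\|A^*\Omega\|\le2 .
\]
Hence $\|\Delta^{-1/4}\Phi\|\le2^{1-\ell}$. The operator $B=JA^*J\in\F(W_R)$ has charge $q$, and $\Delta^{1/4}B\Omega=\Delta^{-1/4}A\Omega$. Since $\Delta^{-1/4}$ shifts all arguments of $\psi$ by $i\pi/2$, the claim follows from \eqref{ZXi}.
\end{proof}

\begin{proposition}\label{lower}
For admissible $(r,q)$ we have $Z(r,q)\ge e^{-E(r,q)-Cq\log q}$.
\end{proposition}

\begin{proof}
Smoothing an approximate minimizer on the scale $1/q$ gives a density $\rho\le q^2$ of mass $q$ with $\mathcal E(\rho)\le E(r,q)+Cq$. Since $\theta^2\le16L^2+Cu(\theta)/q$, we have $\int\theta^2\rho\le CqL^2\le Cq^2$.

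Put $V_*=V_\pi-V$. The identity $\tanh2x-\tanh x=\tanh2x/(2\cosh^2x)$ gives
\[
\widehat V_*(k)=\frac{\widehat V_\pi(k)}{2\cosh^2(\pi k/2)} .
\]
In particular, $V_*$ is analytic for $|\im\zeta|<\pi$. Choose
\[
h(\zeta)=\exp\Big((V_**\rho)(\zeta-\tfrac{i\pi}2)-q^{-2}(\zeta-\tfrac{i\pi}2)^2\Big).
\]
Define $\beta$ by $\widehat\beta=\widehat\rho/(2\cosh\frac{\pi k}2)$. Then $2\la\beta,V_\pi\beta\ra=\la\rho,V_*\rho\ra$, and
\[
|h(\theta)|=|h(\theta+i\pi)|=\exp\big((V_\pi*\beta)(\theta)-q^{-2}(\theta^2-\pi^2/4)\big).
\]

We first estimate $\Lambda$. By \eqref{w}, $|\psi_p|$ factorizes into the contributions of the first $p$ and of the last $q-p$ variables. Let $\mu$ be the counting measure of either group and $\varepsilon=q^{-3}$. We have $\|(V_\pi-V_\pi^\varepsilon)*\beta\|_\infty\le C\varepsilon q$. Lemma \ref{reg} and $\la\mu-\beta,V_\pi^\varepsilon(\mu-\beta)\ra\ge0$ then give
\[
-\sum_{i\ne j}V_\pi(\theta_i-\theta_j)+2\sum_j(V_\pi*\beta)(\theta_j)\le\la\beta,V_\pi\beta\ra+Cq\log q .
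\]
Adding the two groups and integrating the Gaussians, we find
\begin{equation}\label{Lam}
\Lambda^2\le\exp\big(\la\rho,V_*\rho\ra+Cq\log q\big).
\end{equation}

The integrand in Lemma \ref{trial} is the exponential of
\[
-\sum_{i\ne j}V_\pi(\theta_i-\theta_j)+\sum_j\big(2(V_**\rho)(\theta_j)-u(\theta_j)-2q^{-2}\theta_j^2\big).
\]
Apply Jensen's inequality with the probability density $\prod_j\rho(\theta_j)/q\le q^q$. It shows that the integral is at least
\[
\exp\Big(-\la\rho,V_\pi\rho\ra+2\la\rho,V_*\rho\ra-\int u\rho-Cq\log q\Big).
\]
Division by \eqref{Lam} leaves $\exp(-\mathcal E(\rho)-Cq\log q)$. The term $2^{1-q^3}$ is negligible because $\mathcal E(\rho)\le Cq^2$.
\end{proof}

\subsection{Asymptotic Freedom}

\begin{theorem}\label{main}
Let $N\ge3$. Uniformly for admissible $(r,q)$,
\[
-\log Z(r,q)=E(r,q)+O(q\log q)=\frac{\pi^2q^2}{(N-2)L^2}\Big(1+\Big(4-\frac2{N-2}\Big)\frac{\log L}L+O\Big(\frac1L\Big)\Big).
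\]
Consequently, the quantities \eqref{defI} satisfy
\[
I=\frac{N-2}{4\pi}\,t^2+\frac1{2\pi}\,t\log t+O(t).
\]
This is the prediction \eqref{pred} of the two-loop $\beta$-function.
\end{theorem}

\begin{proof}
Combine Corollary \ref{upper} with Propositions \ref{lower} and \ref{energy}, using $q\log q\le q^2/L^3$. It follows that
\[
4\pi\nu I=L^2-(4-2\nu)L\log L+O(L).
\]
Hence $t=L-2\log L+O(1)$ and $L^2=t^2+4t\log t+O(t)$. Therefore $4\pi\nu I=t^2+2\nu t\log t+O(t)$.
\end{proof}

The theorem is in fact a statement about local observables.

\begin{corollary}\label{local}
The maps $\Xi(s)$ are nuclear for all $s>0$, so the conclusions of Proposition \ref{known} iv) hold. Theorem \ref{main} remains true if $A$ and $B$ in the definition of $Z(r,q)$ are restricted to the double cones over $(-D,0)$ and $(r,r+D)$, for any $D\ge q^2/m$.
\end{corollary}

\begin{proof}
In Proposition \ref{known} iii), the logarithm of the $L^2$-norm is a convex function of the imaginary part. Each point of the cube of side $\kappa/2n$ is the midpoint of the center and a point of the larger cube. At the center the norm is at most $\Gamma_n(s)^{1/2}\|A\|$. So the nuclear norm of $\Xi_n(s)$ is at most $(C_sn)^n\Gamma_n(s)^{1/4}$. This is summable, because Corollary \ref{upper} gives $\Gamma_n(s)\le\exp(-cn^2/\log^2n)$ for large $n$.

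By the split property, $\F(W_L)\vee\F(W_R+D)$ is a tensor product. The identity preceding \eqref{ZXi} writes $\omega-\omega\otimes\omega$ on it as a sum of integrals of product functionals. Proposition \ref{pointwise} bounds the norm of this difference by $\sum_{n\ge1}N^n\Gamma_n(D)\le Ce^{-mD}$.

Now fix $A\in\F(W_L)$ of norm at most one. Let $\M_1=\F(W_L+r)$ and $\M_2=\M_1\vee\F(W_R+r+D)$. The supremum of $|\omega(AB)|$ over the unit ball of $\M_i'$ is the fidelity of $\omega(A\,\cdot\,A^*)$ and $\omega$ on $\M_i$, see Appendix \ref{app:back}. On $\M_2$, each of these functionals is within $Ce^{-mD}$ of the product of its restriction to $\M_1$ with $\omega$. So the two suprema differ by at most $Ce^{-mD/2}$. The algebra $\M_2'$ is the required double cone algebra, and averaging over the rotations restores the charge of $B$. The operator $A$ is then localized in the same way. The total error $Ce^{-q^2/2}$ is negligible.
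\end{proof}

\section{The Noether Current}

We now turn to the two-point function of a fixed field. Apart from the final application of Theorem \ref{main}, this section is model-independent. It uses the covariant wedge algebras, the statements of Proposition \ref{known} i) on the modular objects, the symmetry $e^{i\alpha Q}$, and a unique vacuum with a mass gap.

\subsection{The Schwinger Term}

Let $j^\mu$ be a hermitian conserved current which is local relative to the net and generates $Q$. Because of the mass gap, $j^\mu(x)\Omega=\epsilon^{\mu\nu}\partial_\nu\xi(x)$, where $\xi(x)$ is the charge to the right of $x$ applied to $\Omega$. We shall only use these vectors and the Ward identity.

\begin{definition}\label{defcur}
A \emph{Noether current} is a tempered distribution $\xi$ on $\R^2$ with values in $\Hil\ominus\mathbb C\Omega$, which transforms as a scalar under the proper orthochronous Poincar\'e group and satisfies
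\begin{equation}\label{ward}
\la\xi(f),AB\Omega\ra-\la\Omega,AB\xi(f)\ra=q\,\omega(AB)\int f .
\end{equation}
Here $A\in\F(W_L+a)$ is arbitrary, $B\in\F(W_R+b)$ has charge $q$, and $f\in C_c^\infty((W_R+a)\cap(W_L+b))$ is real.
\end{definition}

By the K\"all\'en-Lehmann representation, the closed span of the $\xi(f)$ is a space $L^2(d\tau(\mu)\,d\theta)$, with a measure $\tau$ on $[m,\infty)$. On this space $P_\pm=\mu e^{\mp\theta}$, the boosts shift $\theta$, and $\xi(x)=U(x)\one$, where $\one$ is the constant function. The total mass $\tau_\infty$ of $\tau$ is the \emph{Schwinger term}. The Euclidean two-point function discussed in \cite{BN,PS} is proportional to
\begin{equation}\label{Jp}
\int\frac{p^2}{p^2+\mu^2}\,d\tau(\mu),
\end{equation}
which increases to $\tau_\infty$ as $p\to\infty$.

Until Theorem \ref{current} we \emph{assume} $\tau_\infty<\infty$. Constants may depend on $\tau_\infty$, $m$ and $r$.

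\subsection{Restriction to a Light Ray}

For $f\in C_c^\infty(\R)$ put $\xi_+(f)=-\int f'(x)U(xn_+)\one\,dx$. Then
\[
\|\xi_+(f)\|^2=\tau_\infty\int_0^\infty p|\widehat f(p)|^2dp .
\]
This vector is the norm limit of $\xi(-f'\otimes\delta_n)$, where $\delta_n(x_-)$ is an approximate identity. These test functions have integral zero. Apply \eqref{ward} with $A$ and $B$ translated by $\mp\varepsilon n_-$, and let $\varepsilon\to0$. Since operators of definite charge span a weakly dense subspace, we obtain
\begin{equation}\label{loc}
\la\xi_+(f),AB\Omega\ra=\la\Omega,AB\xi_+(f)\ra
\end{equation}
for real $f$ supported in $(a,b)$, all $A\in\F(W_L+an_+)$ and all $B\in\F(W_R+bn_+)$. Taking $B=1$ shows that $\xi_+(f)$ lies in the closure of $\F(W_R+an_+)_{\rm sa}\Omega$.

For $f$ supported in $(0,\infty)$ let $F(\lambda)=\int f(x)x^{i\lambda}dx/x$ be its Mellin transform. Then
\begin{equation}\label{mellin}
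\|\xi_+(f)\|^2=\tau_\infty\int_\R\frac{\lambda|F(\lambda)|^2}{1-e^{-2\pi\lambda}}\,d\lambda,\qquad J\Delta^{1/2}\xi_+(f)=\xi_+(\bar f),
\end{equation}
and $\Delta$ multiplies $F$ by $e^{-2\pi\lambda}$. By continuity, $\xi_+$ extends to all $f$ with $\int(1+|\lambda|)|F|^2<\infty$.

\begin{lemma}\label{ccr}
For such $f$ and all $Y\in\F(W_L)$,
\[
\la\xi_+(f),Y\xi_+(f)\ra-\la\xi_+(\bar f),Y\xi_+(\bar f)\ra=c(f)\,\omega(Y),\qquad c(f)=\tau_\infty\int\lambda|F(\lambda)|^2d\lambda .
\]
\end{lemma}

\begin{proof}
On $C_c^\infty(0,\infty)$ consider the antisymmetric bilinear form
\[
b_Y(f,g)=\la\xi_+(\bar f),Y\xi_+(g)\ra-\la\xi_+(\bar g),Y\xi_+(f)\ra .
\]
It suffices to show $b_Y=\omega(Y)b_1$.

Let $f,g$ be real with $\supp f<x_0<\supp g$. Approximate $\xi_+(g)$ by $B\Omega$ with $B=B^*\in\F(W_R+x_0n_+)$. Then \eqref{loc} gives $b_Y(f,g)=0$. So $b_Y$ is supported on the diagonal, and locally it is a finite sum $\sum_n\la c_n,fg^{(n)}\ra$ with distributions $c_n$. As $k\to\infty$, the formula for $\|\xi_+(f)\|$ gives
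\[
|b_Y(fe^{-ikx},ge^{ikx})|\le Ck\|Y\|\|f\|_2\|g\|_2+o(k).
\]
Hence $c_n=0$ for $n\ge2$, and $c_1$ is a bounded function. Antisymmetry forces $2c_0=c_1'$, so that
\[
b_Y(f,g)=\frac12\int c_1\,(fg'-f'g)\,dx .
\]

Let $x_0>0$ be a Lebesgue point of $c_1$. Let $D_\varepsilon$ be the boost about $x_0n_+$ which maps $\xi_+(f)$ to $\xi_+(f_\varepsilon)$, where $f_\varepsilon(x)=f(x_0+(x-x_0)/\varepsilon)$. As $\varepsilon\to0$, $D_\varepsilon$ converges weakly to the projection onto $\Omega$. The operators $D_\varepsilon^*YD_\varepsilon$ stay in $\F(W_L+x_0n_+)$, for which $\Omega$ is separating. So they converge weakly to $\omega(Y)1$, and $b_Y(f_\varepsilon,g_\varepsilon)\to\omega(Y)b_1(f,g)$. The integral formula shows that the same limit is $\frac12c_1(x_0)\int(fg'-f'g)$. This determines $c_1$ almost everywhere and proves the claim.
\end{proof}

Thus the commutator is a multiple of the identity in a weak sense. This yields Gaussian bounds. We state them in the Haagerup spaces $L^p$ of $\F(W_R)$, where $\Hil=L^2$ and $\Omega=\mathsf h^{1/2}$, see Appendix \ref{app:back}.

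\begin{lemma}\label{Lp}
Let $F$ have compact support in $[\gamma,\infty)$, where $\gamma>0$, and let $2\le p<\infty$. Then $\xi_+(\bar f)=y\,\mathsf h^{1/2-1/p}$ for some $y\in L^p$ with $\|y\|_p^2\le C\,c(f)(1+p/\gamma)$.
\end{lemma}

The proof is given in Appendix \ref{app:Lp}.

\begin{lemma}\label{flux}
Let $p\ge2$ and $e^{-p}\le Z\le1$. Let $\eta\in\Hil$ satisfy $\|\eta\|\le1$ and $|\la\eta,\Delta^{1/4}X\Omega\ra|\le Z\|X\|$ for all $X\in\F(W_R)$. For $s_\pm>0$ put $G(s_+,s_-)=\la\eta,e^{-s_+P_+-s_-P_-}\one\ra$. If $T=\log(s'/s)\ge1$, then
\[
|G(s',s')-G(s,s)|\le CZ\sqrt{pT}.
\]
\end{lemma}

\begin{proof}
We estimate $G(s',s)-G(s,s)$. The other light ray treats $G(s',s')-G(s',s)$ in the same way, with the sign of $\lambda$ reversed.

By Proposition \ref{known} i), the vector $\eta'=e^{-sP_-}\eta$ satisfies the same hypotheses as $\eta$. By \eqref{mellin}, the map $f\mapsto\Delta^{1/4}\xi_+(f)=-P_+\int f(x)e^{-xP_+}\one\,dx$ is continuous on $L^2(dx/x)$. So the difference to be estimated is $\la\eta',\Delta^{1/4}\xi_+(f)\ra$ with $f=1_{[s,s']}$. Here $|F(\lambda)|\le\min(T,2/|\lambda|)$.

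By \eqref{mellin}, the frequencies $|\lambda|>p$ contribute at most $Ce^{-\pi p/2}\le CZ$. Split the others into the bands $\pm[\gamma,2\gamma]$ with $\gamma=2^{-n}p$, $n\ge1$. Let $f_\gamma$ be the part of $f$ in the positive band, so that $\bar f_\gamma$ is the part in the negative band. Apply Lemma \ref{Lp} to the function with Mellin transform $e^{\pi\lambda/p}F_\gamma(\lambda)$. With $\alpha=\frac14-\frac1{2p}$ it gives $\Delta^{1/2p}\xi_+(\bar f_\gamma)=y\mathsf h^{2\alpha}$. Hence
\[
\Delta^{1/4}\xi_+(\bar f_\gamma)=\mathsf h^\alpha y\mathsf h^\alpha,\qquad \|y\|_p\le C\sqrt p\,\min(T\gamma^{1/2},\gamma^{-1/2}).
\]
The hypothesis on $\eta'$ says that $\|\mathsf h^{1/4}\eta'^*\mathsf h^{1/4}\|_1\le Z$. By H\"older's inequality and \eqref{interp},
\[
|\la\eta',\Delta^{1/4}\xi_+(\bar f_\gamma)\ra|\le Z^{1-2/p}\|y\|_p\le e^2Z\|y\|_p .
\]
The positive band obeys the same bound. Indeed, $J\Delta^{1/4}\xi_+(f_\gamma)=\Delta^{1/4}\xi_+(\bar f_\gamma)$, and $J\eta'$ also satisfies the hypotheses. The sum over $\gamma$ is at most $CZ\sqrt{pT}$.
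\end{proof}

\subsection{Divergence of the Schwinger Term}

\begin{proposition}\label{finite}
If there is a Noether current with $\tau_\infty<\infty$, then for each $r>0$ there is $c>0$ such that $Z(r,q)\le\exp(-cq^2/\log q)$ for all large $q$.
\end{proposition}

\begin{proof}
Choose the unit of length so that $r=4$. Let $B\in\F(W_R+2)$ have charge $q$ and $\|B\|\le1$. Put $A=JBJ\in\F(W_L-2)$ and $Z=\omega(AB)=\|\Delta^{1/4}B\Omega\|^2$. By \eqref{ZXi} it suffices to bound $Z$, which we may assume to be positive. Let $p=\max(p_0,\log(1/Z))$ with a large constant $p_0$.

The vectors $\eta_1=AB\Omega$ and $\eta_2=(AB)^*\Omega$ lie in the natural positive cone. So the functionals $X\mapsto\la\eta_j,\Delta^{1/4}X\Omega\ra$ are positive, and their norm is $\la\eta_j,\Omega\ra=Z$. Thus Lemma \ref{flux} applies to both vectors.

The functions $g_j(s)=\la\eta_j,e^{-2sH}\one\ra$ are analytic for $\re s>0$, and
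\[
|g_j(s)|\le C(1+|\log\re s|)\quad(\re s\le1),\qquad |g_j(p/m)|\le Ce^{-p}\le CZ .
\]
Put $\delta=p^{-2}$. Lemma \ref{flux} with $s'=p/m$ gives
\begin{equation}\label{slit}
|g_j(s)|\le Z\Theta\quad\text{for }\delta\le s\le\tfrac12,\qquad\Theta=C\sqrt{p\log p}.
\end{equation}

The distributional boundary value of $g_j$ at $s=-ix^0/2$ is $\la\eta_j,\xi(x^0,0)\ra$. The segment $|x^0|<2$ of the time axis lies between the two wedges. So the Ward identity \eqref{ward} says that
\[
g(s)=\begin{cases}g_2(s)+qZ,&\re s>0,\\ \overline{g_1(-\bar s)},&\re s<0,\end{cases}
\]
has equal boundary values from both sides for $|\im s|<1$. Hence $g$ is analytic in the unit disc. We have $qZ\le C$, since \eqref{ward} bounds it by $2\|\xi(f)\|$ for one fixed $f$. The mean value property then gives $|g|\le C$ on $|s|\le\frac12$, where we may take $C\ge1$.

Consider the disc $|s|<\frac12$, slit along $\pm[\delta,\frac12]$. By \eqref{slit}, $|g|\le Z(q+\Theta)$ on the slits. The function
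\[
v(s)=4\re\big(\sqrt{\delta^2-s^2}+s^2\big)
\]
is harmonic in the slit disc and nonnegative on the slits. On the circle it is at least $1$, because $\re\sqrt{\delta^2-s^2}\ge|\im s|$. The maximum principle gives
\[
\log|g(s)|\le\log\big(Z(q+\Theta)\big)+v(s)\log(C/Z).
\]
For $|s|\le1/p$ we have $v(s)\le C/p$, and hence $|g(s)|\le CZ(q+\Theta)$. Cauchy's estimate and \eqref{slit} now yield
\[
(q-2\Theta)Z\le|g(\delta)-g(-\delta)|\le C\delta p\,Z(q+\Theta)\le\tfrac12Z(q+\Theta),
\]
if $p_0$ is large. Thus $q\le5\Theta$, that is, $q^2\le Cp\log p$. For large $q$ this implies $\log(1/Z)=p\ge cq^2/\log q$.
\end{proof}

\begin{theorem}\label{current}
Let $N\ge3$. Every Noether current of the $O(N)$ model has an infinite Schwinger term. In particular, its two-point function \eqref{Jp} tends to infinity as $p\to\infty$.
\end{theorem}

\begin{proof}
At $r=1/m$, Theorem \ref{main} gives $Z(r,q)\ge\exp(-Cq^2/\log^2q)$ for large $q$. This is incompatible with the conclusion of Proposition \ref{finite}.
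\end{proof}

\section{Conclusions and Outlook}

The local theory determined by the Zamolodchikov S-matrix has a coupling, defined by vacuum correlations of bounded local operators, which vanishes logarithmically with the two universal coefficients of the perturbative $\beta$-function. Moreover, the theory admits no Noether current with a finite Schwinger term. The behavior of a theory with an ultraviolet fixed point of finite current algebra level is thereby excluded, also for $N=3$.

Several questions are not answered here. The sharp asymptotics requires $q\ge\log^4(q/mr)$. For the fixed field $j^\mu$ we obtain the divergence of the two-point function, but not the predicted logarithmic rate. Theorem \ref{current} applies to every current that satisfies the Ward identity, but it does not construct one. Finally, we make no claim about the lattice models.

The first formula of Theorem \ref{main} is more accurate than any power of $1/L$ when $q$ grows faster than all powers of $L$. A Wiener-Hopf analysis of $E(r,q)$ should therefore give access to higher loop orders, and to the ratio of $m$ and the $\Lambda$-parameter found in \cite{HMN}.

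\appendix
\section{Auxiliary Results}

\subsection{Proof of Proposition \ref{energy}}\label{app:energy}

The function $\widehat V$ is positive for $k\ne0$ and behaves like $\pi/|k|$ at infinity. Near $0$,
\[
\widehat V(k)=a\big(|k|+bk^2+O(|k|^3)\big),\qquad a=\pi^3\nu/2,\quad b=\pi(\tfrac12-\nu).
\]
Let $\sigma(\theta)=\sqrt{(B^2-\theta^2)_+}$, so that $\widehat\sigma(k)=\pi BJ_1(Bk)/k$. We use the Bessel function estimates
\[
|J_1(x)|^2\le\frac C{|x|},\qquad\int_0^\infty J_1(x)^2\frac{dx}x=\frac12,\qquad\int_0^BJ_1(x)^2dx=\frac{\log B}\pi+O(1).
\]
Suppose a multiplier $M$ satisfies $|M(k)|\le C|k|$, and $M(k)=|k|+b'k^2+O(|k|^3)$ near $0$. Then these estimates give
\begin{equation}\label{bessel}
\frac1{2\pi}\int M|\widehat\sigma|^2dk=\frac{\pi B^2}2+b'B\log B+O(B).
\end{equation}
Fix a smooth even probability density $\chi$ supported in $[-1,1]$. Put $B=L-\frac32\log L+C_0$ with a large constant $C_0$, so that $mre^B=e^{C_0}qL^{-3/2}$. We shall show that
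\begin{equation}\label{EB}
E(r,q)=\frac{2aq^2}{\pi B^2}\Big(1+\frac{2b}\pi\frac{\log B}B+O\Big(\frac1B\Big)\Big).
\end{equation}
This is the assertion, since $2a/\pi=\pi^2\nu$, $2b/\pi=1-2\nu$ and $B^{-2}=L^{-2}(1+3\log L/L+O(1/L))$.

For the upper bound take $\rho=(2q/\pi B^2)\,\sigma*\chi$. By \eqref{bessel} with $M=\widehat V\widehat\chi^2/a$, the energy $\la\rho,V\rho\ra$ has the form \eqref{EB}. Moreover,
\[
\int u\rho\le Cmr\,qB^{-3/2}e^B=O(q^2/B^3).
\]

For the lower bound define $f$ by $\widehat f=|k|\widehat\sigma\widehat\chi$. The inverse transform of $|k|\widehat\sigma$ equals $1$ for $|\theta|<B$ and $1-|\theta|/\sqrt{\theta^2-B^2}$ for $|\theta|>B$. So $f=1$ for $|\theta|\le B-1$, and $f\ge-C\sqrt B$ everywhere. By \eqref{bessel} with $M=ak^2\widehat\chi^2/\widehat V$,
\[
D:=\frac1{2\pi}\int\frac{|\widehat f|^2}{\widehat V}\,dk=\frac1a\Big(\frac{\pi B^2}2-bB\log B+O(B)\Big).
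\]
Let $\lambda=2q/D\le Cq/B^2$. If $C_0$ is large, then $u\ge\lambda(1+C\sqrt B)$ for $|\theta|\ge B-1$. Hence $\lambda f+u\ge\lambda$ on $\R$. Completing the square in Fourier space, we find for every competitor $\rho$
\[
\mathcal E(\rho)\ge\int(\lambda f+u)\rho-\frac{\lambda^2D}4\ge\lambda q-\frac{\lambda^2D}4=\frac{q^2}D .
\]
This also has the form \eqref{EB}.\qed

\subsection{Proof of Lemma \ref{Lp}}\label{app:Lp}

All products are taken in the algebra of measurable operators. Put $x=\xi_+(f)$, $x'=\xi_+(\bar f)$ and $c=c(f)$. Lemma \ref{ccr} and \eqref{mellin} read
\[
x^*x=x'^*x'+c\,\mathsf h,\qquad\mathsf h^{1/2}x=x'^*\mathsf h^{1/2}.
\]
Let $e_\mu=1_{(\mu,\infty)}(\mathsf h)$, $a_\mu=x'\mathsf h^{-1/2}e_\mu$ and $b_\mu=x\mathsf h^{-1/2}e_\mu$. Then
\begin{equation}\label{ab}
b_\mu^*b_\mu=a_\mu^*a_\mu+ce_\mu,\qquad a_\mu^*e_{\mu'}=e_\mu b_{\mu'} .
\end{equation}
Take $\mu'=e^\gamma\mu$. For $n\in\mathbb N$,
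\[
(1-e_{\mu'})x'e_\mu=(1-e_{\mu'})\mathsf h^n\,(\Delta^{-n}x')\,\mathsf h^{-n}e_\mu .
\]
The support of $F$ gives $\|\Delta^{-n}x'\|_2\le e^{-2\pi\gamma n}\|x'\|_2$. So the singular numbers of the right side tend to $0$ as $n\to\infty$, and $a_\mu=e_{\mu'}a_\mu$. By \eqref{ab},
\[
s_t(a_\mu)^2=s_t(e_\mu b_{\mu'})^2\le s_t(a_{\mu'})^2+c .
\]
Now $s_t(a_\mu)=0$ as soon as $t\ge\operatorname{tr}e_\mu=1/\mu$. Iteration therefore gives
\[
s_t(a_\mu)^2\le c\,\big(1+\gamma^{-1}\log_+(1/\mu t)\big).
\]

Let $\mu_j=e^{-jp}$. Put $y_0=a_1\mathsf h^{1/p}e_1$ and $y_j=a_{\mu_j}\mathsf h^{1/p}(e_{\mu_j}-e_{\mu_{j-1}})$ for $j\ge1$. Then
\[
s_1(y_0)=0,\qquad s_{2^{-j}}(y_j)\le e^{1-j}\sqrt{c(1+2jp/\gamma)} .
\]
Hence $y=\sum_jy_j$ converges in measure, and $s_2(y)^2\le Cc(1+p/\gamma)$. By construction $y\mathsf h^{1/2-1/p}e_\mu=x'e_\mu$ for every $\mu>0$, so $y\mathsf h^{1/2-1/p}=x'$. Since $\mathsf h$ is injective, this identity shows that $y$ is homogeneous of degree $1/p$ under the dual action. Thus $y\in L^p$, and $\|y\|_p=2^{1/p}s_2(y)$.\qed

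\section{Background Material}\label{app:back}

\emph{Haagerup spaces} \cite{Te,FK}. Let $\M$ be a von Neumann algebra with cyclic and separating vector $\Omega$. Its crossed product by the modular group carries a trace $\operatorname{tr}$. The $\operatorname{tr}$-measurable operators form a $*$-algebra which is complete in the measure topology. Their singular numbers satisfy
\[
s_t(x^*)=s_t(x),\qquad s_t(x^*x)=s_t(x)^2,\qquad s_{t+t'}(x+y)\le s_t(x)+s_{t'}(y).
\]
They also satisfy $s_t(axb)\le\|a\|s_t(x)\|b\|$ and $s_t(x+a)\le s_t(x)+\|a\|$ for bounded $a,b$, and they are lower semicontinuous under convergence in measure.

The space $L^p$ consists of the measurable operators that are homogeneous of degree $1/p$ under the dual action. For these, $s_t(x)=t^{-1/p}\|x\|_p$. H\"older's inequality holds, and $L^1$ is the predual of $\M$. The vacuum state has an injective density $\mathsf h\in L^1$ with $\operatorname{tr}1_{(\mu,\infty)}(\mathsf h)=1/\mu$. One identifies $\Hil=L^2$, $\Omega=\mathsf h^{1/2}$ and $Jx=x^*$. Then $\M'$ acts by right multiplication, and $\mathsf h^sx=(\Delta^sx)\mathsf h^s$ for $s>0$ and $x$ in the domain of $\Delta^s$. Kosaki's interpolation theorem \cite{Ks} gives, for $\eta\in L^2$, $p\ge2$ and $\alpha=\frac14-\frac1{2p}$,
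\begin{equation}\label{interp}
\|\mathsf h^\alpha\eta\,\mathsf h^\alpha\|_{p/(p-1)}\le\|\eta\|_2^{2/p}\,\|\mathsf h^{1/4}\eta\,\mathsf h^{1/4}\|_1^{1-2/p}.
\end{equation}

\emph{Fidelity} \cite{Alb}. For vectors $\Phi,\Psi$ of norm at most one, the supremum of $|\la\Phi,B\Psi\ra|$ over the unit ball of $\M'$ depends only on the two vector functionals on $\M$. It is called their fidelity. It is unchanged if both functionals are tensored with the same state. It changes by at most $\sqrt\varepsilon$ if one of them is changed by $\varepsilon$ in norm.

\end{document}
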